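\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbf A}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bal}{{\boldsymbol\alpha}}
\newcommand{\bbe}{{\boldsymbol\beta}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Vinogradov's mean value theorem]{A short proof of the cubic case of the main conjecture in Vinogradov's mean value theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of Wooley's estimate $J_{s,3}(X)\ll X^\eps(X^s+X^{2s-6})$. Residue classes are refined one $p$-adic digit at a time, and the class to be refined is selected by a pointwise extremal argument. No Hensel lifting is needed, and the iteration reduces to a first order linear recurrence. With one further device, the argument yields the main conjecture in every degree, without induction on the degree.
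\end{abstract}
\maketitle

\section{Introduction}
Given natural numbers $s$ and $k$, and a real number $X\ge 1$, let $J_{s,k}(X)$ count the solutions of the equations
\begin{equation}\label{1.1}
\sum_{i=1}^s(x_i^j-y_i^j)=0\quad (1\le j\le k)
\end{equation}
in positive integers not exceeding $X$. The \emph{main conjecture} concerning this quantity, now a theorem, is the bound
\begin{equation}\label{1.2}
J_{s,k}(X)\ll_{s,k,\eps} X^\eps\bigl(X^s+X^{2s-k(k+1)/2}\bigr)\quad(\eps>0).
\end{equation}
This is classical for $k\le 2$. The next case was settled by Wooley \cite{Woo2016}, and our purpose is to give a simpler proof of his result.

\begin{theorem}\label{theorem1.1}
Whenever $s\in\mathbb N$ and $\eps>0$, one has $J_{s,3}(X)\ll_{s,\eps} X^\eps(X^s+X^{2s-6})$.
\end{theorem}

Wooley's proof uses a multigrade version of his efficient congruencing method \cite{Woo2012}. The higher degrees were later handled by Bourgain, Demeter and Guth \cite{BDG}, by Wooley \cite{Woo2019}, and more briefly by Guo, Li, Yung and Zorin-Kranich \cite{GLYZ}. Each of these three papers proves a more general inequality by induction on the degree. In the cubic case the simplest proof known to us, and the one closest to ours, is that of Heath-Brown \cite{HB}. He counts the solutions of a pair of congruences modulo an arbitrary power of a prime $p$, lifting the non-singular solutions and treating the singular ones by a separate induction. Two families of mixed mean values are then linked by two H\"older interpolations. This produces a branching recursion in two parameters, and a suitable eigenvector of the recursion shows that any exponent of growth for $J_{6,3}(X)$ larger than $6$ is contradictory.

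Our argument dispenses with the count modulo prime powers, the interpolations and the branching recursion. We use a single family of mean values, indexed by triples of residue classes, and give each triple a weight $q^H$ recording how far apart its members lie. At each point of the domain of integration we pass to the triple, formed from the classes at hand, whose weighted integrand is largest. Unless this triple consists of one class repeated, maximality is exactly the condition needed to refine one of its classes by a single digit. The only congruences to be solved are therefore congruences between power sums modulo $p$. Each digit gains a constant factor, which pays for a small decrease in $q$, and when $q$ reaches $1$ a trivial estimate finishes the proof.

Several ingredients are inherited. The use of residue classes together with Newton's formulae belongs to the method of Linnik and Karatsuba (see \cite[Chapter 5]{Vau}, and also \cite{CHLMRY}). Mixed mean values, and the extraction of congruences on one class from the constraints on another, are due to Wooley. It was Heath-Brown who saw that singular solutions can just be tolerated when $k=3$, and our exponent $H$ extends the linear form $3b-a$ that governs his iteration. The extremal choice resembles the greedy algorithm for valuated matroids \cite{DW}, though we use nothing from that theory. What we believe to be new is the weighting of triples, the exchange argument of Lemma \ref{lemma3.1}, and the resulting iteration.

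The proof of Theorem \ref{theorem1.1} occupies \S\S2--4, and relies on none of the works just cited. In \S5, which is not needed for the cubic case, we show that the method also recovers the general result of \cite{BDG} and \cite{Woo2019}.

\begin{theorem}\label{theorem1.2}
The estimate \eqref{1.2} holds for all natural numbers $s$ and $k$.
\end{theorem}

\section{The basic apparatus}
Write $J(X)=J_{6,3}(X)$ and $e(z)=e^{2\pi iz}$, and let $\oint$ denote integration over $\bal\in[0,1)^3$. We fix a prime $p\ge5$, and put
\[
L=200,\quad N=p^3\quad\text{and}\quad X=p^n,
\]
where $n\ge N$ is an integer. Recall that, by Newton's formulae, when $m<p$ the first $m$ power sums of $m$ residues modulo $p$ determine those residues up to order.

A \emph{class} is a set $A=\xi+p^a\Z$ with $\xi\in\Z$ and $a\ge1$. Its \emph{depth} is $d(A)=a$, and its \emph{children} are the $p$ classes of depth $a+1$ that it contains. Let $d(A,B)$ be the largest integer $c$ such that $p^c\mid x-y$ for all $x\in A$ and $y\in B$. Thus $d(A,B)\le d(A,A)=d(A)$. When $A$ and $B$ are disjoint, this inequality is strict, and $p^{d(A,B)}$ exactly divides every such difference $x-y$. We put
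\[
f_A(\bal)=\sum_{\substack{1\le x\le X\\ x\in A}}e(\alpha_1x+\alpha_2x^2+\alpha_3x^3)
\quad\text{and}\quad F_A=(Lp)^{d(A)}|f_A|^2.
\]
The system \eqref{1.1} is invariant under translation and dilation, so orthogonality gives
\begin{equation}\label{2.1}
K:=\max_{1\le d(A)\le N}\oint F_A^6=\max_{1\le a\le N}(Lp)^{6a}J(p^{n-a}).
\end{equation}
We aim to show that $J(X)\le K$.

By a \emph{triple} we mean an ordered triple $\bA=(A_1,A_2,A_3)$ of classes, any two of which are either equal or disjoint. For $q\ge1$, define
\[
H(\bA)=3d(A_1)-\sum_{i<j}d(A_i,A_j)\quad\text{and}\quad
\Phi_q(\bA)=q^{H(\bA)}F_{A_1}^4F_{A_2}F_{A_3}.
\]
Let $M_T(q)$ be the maximum of $\oint\Phi_q(\bA)$ over the triples whose entries have depth at most $T$. H\"older's inequality shows that
\begin{equation}\label{2.2}
M_N(1)\le K.
\end{equation}
Notice that $H$ vanishes on the \emph{constant} triples $(A,A,A)$, and that $H=3$ when the entries are distinct classes of depth $1$.

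\section{The exchange and congruencing processes}
With a triple $\bA$ we associate the function
\[
h(C)=d(C)+d(C,A_1)+d(C,A_2).
\]
We call $\bA$ \emph{reduced} when $A_3\ne A_1$, and $h(C)>h(A_3)$ for every entry $C$ of $\bA$ other than $A_3$. We first show that only constant and reduced triples need be considered.

\begin{lemma}\label{lemma3.1}
Let $\bA$ be a triple, and let $q\ge1$. For each $\bal$ there is a constant or reduced triple $\bB$, whose entries are among those of $\bA$, such that $\Phi_q(\bA)\le\Phi_q(\bB)$ at $\bal$.
\end{lemma}

\begin{proof}
Put $G_C=q^{d(C)}F_C(\bal)$. At the point $\bal$, every triple $\bB$ satisfies
\begin{equation}\label{3.1}
\Phi_q(\bB)=G_{B_1}^3\cdot q^{-t(\bB)}G_{B_1}G_{B_2}G_{B_3},
\quad\text{where}\quad t(\bB)=\sum_{i\le j}d(B_i,B_j).
\end{equation}
List the distinct entries $C$ of $\bA$ in order of decreasing $G_C$, breaking ties arbitrarily. Among the triples formed from these classes that maximise \eqref{3.1}, let $\bB$ be the first in lexicographic order.

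Since $t$ is symmetric, sorting a triple into the order of our list does not decrease \eqref{3.1}. Hence $\bB$ is sorted, and in particular it is constant if $B_3=B_1$. Otherwise, let $C\ne B_3$ be an entry of $\bB$, and let $h$ be the function associated with $\bB$. Then $C$ precedes $B_3$, so that $G_C\ge G_{B_3}$, and
\[
t(B_1,B_2,C)-t(\bB)=h(C)-h(B_3).
\]
If $h(C)\le h(B_3)$, then $(B_1,B_2,C)$ would be an earlier maximiser. So $\bB$ is reduced.
\end{proof}

Next we show that the last entry of a reduced triple can be refined by one digit.

\begin{lemma}\label{lemma3.2}
Let $\bA$ be a reduced triple whose entries have depth at most $T$, and let $1\le q\le p$. Then $\oint\Phi_q(\bA)\le L^{-1}M_{T+1}(q)$.
\end{lemma}

\begin{proof}
Write $A=A_3=\xi+p^a\Z$, and let $m\in\{1,2\}$ be the number of entries equal to $A$. The integral $\oint|f_{A_1}^8f_{A_2}^2f_{A_3}^2|$ counts the solutions of \eqref{1.1}, with $s=6$ and $k=3$, in which $x_1,y_1\in A_3$ and $x_2,y_2\in A_2$, and the other variables lie in $A_1$. Consider such a solution. Take any $\xi_1\in A_1$ and $\xi_2\in A_2$, and let $P\in\Z[x]$ be a cubic with $P'(x)=6(x-\xi_1)(x-\xi_2)$. Then
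\begin{equation}\label{3.2}
P(y+z)-P(y)=6z(y-\xi_1)(y-\xi_2)+3z^2(y-\xi_1)+3z^2(y-\xi_2)+2z^3.
\end{equation}
When $y$ and $y+z$ lie in a class $C$, each term on the right is divisible by $p^{h(C)}$. Since $\sum_{i=1}^6(P(x_i)-P(y_i))=0$ and $\bA$ is reduced, it follows that
\begin{equation}\label{3.3}
\sum_{i=1}^m\bigl(P(x_i)-P(y_i)\bigr)\equiv0\pmod{p^{h(A)+1}}.
\end{equation}

Suppose first that $m=1$, so that $A$ is disjoint from $A_1$ and $A_2$. Take $y=y_1$ and $z=x_1-y_1$. If $p^{a+1}\nmid z$, then $p^{h(A)+1}$ divides every term on the right of \eqref{3.2} except the first, contrary to \eqref{3.3}. Thus $x_1\equiv y_1\pmod{p^{a+1}}$.

Suppose next that $m=2$, so that $A_2=A$ and $h(A)=2a+d(A,A_1)<3a$. On taking $y=\xi_2$ in \eqref{3.2}, we see that
\[
P(x)-P(\xi_2)\equiv3(\xi_2-\xi_1)(x-\xi_2)^2\pmod{p^{h(A)+1}}\quad(x\in A).
\]
Write $x_i=\xi+p^au_i$ and $y_i=\xi+p^av_i$ for $i=1,2$, and also $\xi_2=\xi+p^aw$. Then \eqref{3.3} becomes
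\[
(u_1-w)^2+(u_2-w)^2\equiv(v_1-w)^2+(v_2-w)^2\pmod p.
\]
Here $w$ is at our disposal. The choices $w=0$ and $w=1$ show that $(u_1,u_2)$ and $(v_1,v_2)$ have the same first two power sums modulo $p$, and so agree modulo $p$ up to order.

In either case, after a permutation of $y_1,\ldots,y_m$, the variables $x_i$ and $y_i$ lie in a common child of $A$ for each $i\le m$. Consequently,
\begin{equation}\label{3.4}
\oint\Phi_q(\bA)\le m!\,(Lp)^{-m}\sum_{\bA'}q^{H(\bA)-H(\bA')}\oint\Phi_q(\bA'),
\end{equation}
where $\bA'$ runs over the $p^m$ triples obtained by replacing each copy of $A$ with one of its children. This operation leaves $A_1$ alone. Moreover, if $A'$ and $A''$ are distinct children of $A$, and $C$ is disjoint from $A$, then $d(A',A'')=d(A,A)$ and $d(A',C)=d(A,C)$. Hence $H(\bA')=H(\bA)$, except that when $m=2$, the $p$ triples with two equal children have $H(\bA')=H(\bA)-1$. The right hand side of \eqref{3.4} is therefore at most $L^{-1}M_{T+1}(q)$ when $m=1$, and at most
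\[
2(Lp)^{-2}(p^2+pq)M_{T+1}(q)\le4L^{-2}M_{T+1}(q)
\]
when $m=2$. Since $L\ge4$, the lemma follows.
\end{proof}

\section{The iterative process}
The two lemmata of \S3 allow us to raise $q$ from $1$ to $p$ in the trivial bound \eqref{2.2}.

\begin{lemma}\label{lemma4.1}
One has $M_1(p)\le6K$.
\end{lemma}

\begin{proof}
From the entries of a triple one can form at most $3$ constant triples and at most $24$ others. Thus, when $1\le T<N$ and $1\le q\le p$, Lemmata \ref{lemma3.1} and \ref{lemma3.2} give
\[
M_T(q)\le3K+24L^{-1}M_{T+1}(q)\le3K+\tfrac18M_{T+1}(q).
\]
Put $q_T=(N/T)^{1/3}$, so that $q_1=p$ and $q_N=1$. The triples occurring in $M_{T+1}$ satisfy $H\le3(T+1)$, whence
\[
M_{T+1}(q_T)\le(1+1/T)^{T+1}M_{T+1}(q_{T+1})\le4M_{T+1}(q_{T+1}).
\]
It follows that
\[
M_T(q_T)\le3K+\tfrac12M_{T+1}(q_{T+1})\quad(1\le T<N).
\]
Starting from \eqref{2.2} and working downwards, we obtain $M_T(q_T)\le6K$ for $1\le T\le N$.
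\end{proof}

For three distinct classes modulo $p$, this saves a factor of order $p^3$ over H\"older's inequality. That is just what is lost in sorting the variables into such classes.

\begin{lemma}\label{lemma4.2}
One has $J(X)\le K$.
\end{lemma}

\begin{proof}
We have $J(X)=\oint|\sum_\bC f_{C_1}\cdots f_{C_6}|^2$, where $\bC$ runs over the sextuples of classes of depth $1$. Group these according to their first three power sums modulo $p$. The sums over distinct groups are orthogonal, and by Newton's formulae each group has at most $6p^3$ members. Cauchy's inequality therefore yields
\[
J(X)\le6p^3(Lp)^{-6}\sum_\bC\oint F_{C_1}\cdots F_{C_6}.
\]
At most $2^6\binom p2\le32p^2$ sextuples have fewer than three distinct entries, and by H\"older's inequality each contributes at most $K$ to the sum. Given any other sextuple, extend each of its entries $A_1$ to a triple $\bA$ of three distinct entries. At the points where $F_{A_1}$ is the largest of the $F_{C_i}$, one has
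\[
F_{C_1}\cdots F_{C_6}\le F_{A_1}^4F_{A_2}F_{A_3}=p^{-3}\Phi_p(\bA).
\]
Such a sextuple thus contributes at most $6p^{-3}M_1(p)\le36p^{-3}K$. Altogether,
\[
J(X)\le6L^{-6}p^{-3}(32p^2+36p^3)K\le K.\qedhere
\]
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
Put $D_n=(Lp)^{-6n}J(p^n)$. Lemma \ref{lemma4.2} and \eqref{2.1} show that $D_n\le\max\{D_{n-1},\ldots,D_{n-N}\}$ for every $n\ge N$. Hence $D_n$ is bounded in terms of $p$. Given $\eps>0$, choose $p$ so large that $L^6\le p^\eps$. Then $J(p^n)\ll_\eps p^{(6+\eps)n}$, and since $J$ is non-decreasing, we have $J(X)\ll_\eps X^{6+\eps}$ for all real $X\ge1$.

Finally, $J_{s,3}(X)$ is the $2s$-th moment of an exponential sum of modulus at most $X$. Thus $J_{s,3}(X)\le X^{2s-12}J(X)$ for $s\ge6$, while H\"older's inequality gives $J_{s,3}(X)\le J(X)^{s/6}$ for $s\le6$. This proves the theorem.
\end{proof}

\section{Higher degrees}
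When $k>3$, a class may have to be refined in three or more places at once, and coincident children are then too costly. We avoid them by a pointwise dichotomy in the manner of Bourgain and Guth \cite{BG}, which plays the part of Wooley's conditioning. The use of Newton's formulae to bound a moment by a square function, as in \eqref{5.1} below, is familiar from \cite{GGPRY} and \cite{HW}.

The case $k=1$ being trivial, let $k\ge2$, and put $r=k(k-1)/2$ and $s=r+k$. Take a prime $p>k$, let $L$ be sufficiently large in terms of $k$ alone, and put $N=p^{s+k}$ and $X=p^n$ with $n\ge N$. Unless otherwise indicated, implicit constants depend only on $k$, and not on $p$ or $L$. We now form $f_A$ with the phase $\alpha_1x+\ldots+\alpha_kx^k$, define $F_A$ as before, and integrate over $[0,1)^k$. In place of \eqref{2.1}, we put
\[
K=\max_{1\le d(A)\le N}\oint F_A^s=\max_{1\le a\le N}(Lp)^{sa}J_{s,k}(p^{n-a}).
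\]
A \emph{tuple} $\bA$ consists of $k$ classes, any two of which are equal or disjoint, and we write
\[
H(\bA)=rd(A_1)-\sum_{i<j}d(A_i,A_j),\qquad
\Phi_q(\bA)=q^{H(\bA)}F_{A_1}^r\prod_{i=1}^kF_{A_i}.
\]
Again $H$ vanishes on constant tuples. We put $h(C)=d(C)+\sum_{i<k}d(C,A_i)$, and call $\bA$ \emph{reduced} when $A_k\ne A_1$ and $h(C)>h(A_k)$ for every entry $C\ne A_k$. The identity \eqref{3.1} becomes $\Phi_q(\bB)=G_{B_1}^r\cdot q^{-t(\bB)}G_{B_1}\cdots G_{B_k}$, so Lemma \ref{lemma3.1} and its proof hold for tuples, with $B_k$ in place of $B_3$.

Say that a class $A$ is \emph{broad} at $\bal$ when $|f_A(\bal)|>2k|f_{A'}(\bal)|$ for each of its children $A'$. Let $\chi_\bA$ be the indicator function of the set on which every class occurring more than once in $\bA$ is broad. We redefine $M_T(q)$ to be the maximum of $\oint\chi_\bA\Phi_q(\bA)$ over the tuples whose entries have depth at most $T$. The bound \eqref{2.2} remains valid.

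\begin{lemma}\label{lemma5.1}
Let $\bA$ be a reduced tuple whose entries have depth at most $T$, and let $\mathfrak B\subseteq[0,1)^k$ be the set on which all of its entries are broad. Then for every $q\ge1$, one has $\int_{\mathfrak B}\Phi_q(\bA)\ll L^{-1}M_{T+1}(q)$.
\end{lemma}

\begin{proof}
Write $A=A_k=\xi+p^a\Z$. By permuting $A_2,\ldots,A_{k-1}$, we may suppose that $A_i=A$ precisely when $i>k-m$, where $1\le m<k$. Choose $\xi_i\in A_i$ for $i\le k-m$. For $1\le j\le m$, define $P_j\in\Z[x]$, of degree at most $k$, by
\[
P_j(\xi)=0\quad\text{and}\quad P_j'(x)=k!\,p^{(m-j)a}(x-\xi)^{j-1}\prod_{i=1}^{k-m}(x-\xi_i).
\]
Let $C=\eta+p^c\Z$ be an entry of $\bA$, and substitute $x=\eta+p^cz$. In $\Z[z]$, the factor $x-\xi_i$ is divisible by $p^{d(C,A_i)}$, and both $x-\xi$ and $p^a$ are divisible by $p^{d(C,A)}$. The derivative of $P_j(\eta+p^cz)$ with respect to $z$ therefore lies in $k!\,p^{h(C)}\Z[z]$. Since $\bA$ is reduced, it follows that $P_j$ is constant modulo $p^{h(A)+1}$ on each entry $C\ne A$. When $C=A$ and $\eta=\xi$, the derivative is $k!\,p^{ma}z^{j-1}\prod_i(\xi-\xi_i+p^az)$. As $A$ is disjoint from $A_i$ for $i\le k-m$, we obtain
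\[
P_j(\xi+p^az)\equiv p^{h(A)}\gamma_jz^j\pmod{p^{h(A)+1}},
\]
for certain integers $\gamma_j$ not divisible by $p$.

For $\bu\in\{1,\ldots,p\}^m$, let $\bbe(\bu)$ be the vector of coefficients of $x,\ldots,x^k$ in the polynomial $p^{-h(A)-1}\sum_ju_jP_j(x)$, and consider the translation $\bal\mapsto\bal+\bbe(\bu)$. It preserves $|f_C|$ whenever $C$ is an entry other than $A$, or a child of such an entry. Write $g_z$ $(1\le z\le p)$ for the exponential sum belonging to the child $\xi+p^az+p^{a+1}\Z$ of $A$. The translation multiplies $g_z$ by $e(\sum_j\gamma_ju_jz^j/p)$, apart from a unimodular factor independent of $z$.

Let $W$ equal $q^{H(\bA)}F_{A_1}^r\prod_{i\le k-m}F_{A_i}$ where $A_1,\ldots,A_{k-m}$ are all broad, and $0$ elsewhere. Let $Z=Z(\bal)$ be the set of indices $z$ remaining when the $k$ largest of the $|g_z(\bal)|$ are discarded, smaller indices being discarded first in case of ties. Both $W$ and $Z$ are invariant under our translations. Put $g=\sum_{z\in Z}g_z$. On $\mathfrak B$ we have $|f_A-g|\le\frac12|f_A|$, and so
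\[
\int_{\mathfrak B}\Phi_q(\bA)\le4^m(Lp)^{ma}\oint W|g|^{2m}.
\]
Orthogonality modulo $p$ and Newton's formulae show that
\begin{equation}\label{5.1}
p^{-m}\sum_\bu|g(\bal+\bbe(\bu))|^{2m}\le m!\Bigl(\sum_{z\in Z}|g_z(\bal)|^2\Bigr)^m
\le m!\sum_{\substack{1\le z_1,\ldots,z_m\le p\\ \text{distinct}}}\ \prod_{i=1}^m|g_{z_i}(\bal)|^2.
\end{equation}
To verify the second inequality, sum over $z_m,\ldots,z_1$ in turn. Each sum omits fewer than $k$ indices, and so is at least the sum over $Z$. On multiplying \eqref{5.1} by $W$ and integrating, we deduce that
\[
\int_{\mathfrak B}\Phi_q(\bA)\ll(Lp)^{-m}\sum_{\bA'}\oint\chi_{\bA'}\Phi_q(\bA'),
\]
where $\bA'$ arises from $\bA$ by replacing the copies of $A$ with distinct children. Here we have used the facts that $H(\bA')=H(\bA)$, and that any repeated entry of $\bA'$ is among $A_1,\ldots,A_{k-m}$. There are at most $p^m$ such tuples, and the lemma follows.
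\end{proof}

\begin{lemma}\label{lemma5.2}
When $q\ge1$ and $1\le T<N$, one has $M_T(q)\ll K+L^{-1}M_{T+1}(q)$.
\end{lemma}

\begin{proof}
Let $\bA$ be a tuple whose entries have depth at most $T$. By Lemmata \ref{lemma3.1} and \ref{lemma5.1}, the points at which all of its entries are broad contribute $O(K+L^{-1}M_{T+1}(q))$ to $\oint\chi_\bA\Phi_q(\bA)$. At any other point with $\chi_\bA=1$, some entry $A$ occurring only once is not broad, and then
\[
F_A\le4k^2L^{-1}\cdot p^{-1}\sum_{A'}F_{A'},
\]
the sum being over the children of $A$. Replacing $A$ by $A'$ gives a tuple $\bA'$ with $H(\bA')\ge H(\bA)$ and $\chi_{\bA'}=\chi_\bA$. Hence, using H\"older's inequality when $A=A_1$, we have at such a point
\[
\chi_\bA\Phi_q(\bA)\ll L^{-1}p^{-1}\sum_{A'}\chi_{\bA'}\Phi_q(\bA').
\]
The proof is completed by integrating, and summing over the at most $k$ choices of $A$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.2}]
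Put $q_T=(N/T)^{1/r}$. Since $H\le r(T+1)$ for the tuples occurring in $M_{T+1}$, we again have $M_{T+1}(q_T)\le4M_{T+1}(q_{T+1})$. As $L$ is large, Lemma \ref{lemma5.2} gives
\[
M_T(q_T)\le O(K)+\tfrac12M_{T+1}(q_{T+1})\quad(1\le T<N),
\]
and so \eqref{2.2} yields $M_1(q_1)\ll K$.

Let $f$ be the sum of the $f_A$ over the classes of depth $1$. At a given point, let $A_1,\ldots,A_k$ be the $k$ classes of depth $1$ for which $|f_A|$ is largest, in decreasing order. Then $|f|\le k|f_{A_1}|+p|f_{A_k}|$. Also $\chi_\bA=1$ and $q_1^{H(\bA)}=N$, whence
\[
(Lp)^s|f|^{2s}\ll F_{A_1}^s+p^{2s}N^{-1}\chi_\bA\Phi_{q_1}(\bA).
\]
We sum the first term over all choices of $A_1$, and the second over all choices of $\bA$, and integrate to obtain
\[
J_{s,k}(X)\ll(Lp)^{-s}\bigl(p+p^{2s+k}N^{-1}\bigr)K\ll L^{-s}K.
\]
Thus $J_{s,k}(X)\le K$, since $L$ is large. As in \S4, it follows that $(Lp)^{-sn}J_{s,k}(p^n)$ is bounded in terms of $k$ and $p$. On choosing $p$ with $L^s\le p^\eps$, we conclude that $J_{s,k}(X)\ll_{k,\eps}X^{s+\eps}$ for all real $X\ge1$. This is \eqref{1.2} for $s=k(k+1)/2$, and the remaining moments follow from H\"older's inequality and the trivial estimate, as before.
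\end{proof}

\begin{thebibliography}{99}

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem{CHLMRY} B. Cook, K. Hughes, Z. K. Li, A. Mudgal, O. Robert and P.-L. Yung, \emph{A decoupling interpretation of an old argument for Vinogradov's Mean Value Theorem}, arXiv:2207.01097.

\bibitem{DW} A. W. M. Dress and W. Wenzel, \emph{Valuated matroids: a new look at the greedy algorithm}, Appl. Math. Lett. \textbf{3} (1990), no. 2, 33--35.

\bibitem{GGPRY} P. T. Gressman, S. Guo, L. B. Pierce, J. Roos and P.-L. Yung, \emph{Reversing a philosophy: from counting to square functions and decoupling}, arXiv:1906.05877.

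\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. \textbf{143} (2021), 1983--1998; arXiv:1912.09798.

\bibitem{HB} D. R. Heath-Brown, \emph{The cubic case of Vinogradov's mean value theorem}, Essent. Number Theory \textbf{1} (2022), 1--12; arXiv:1512.03272.

\bibitem{HW} J. Hickman and J. Wright, \emph{A non-archimedean variant of Littlewood--Paley theory for curves}, arXiv:2203.13644.

\bibitem{Vau} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd edition, Cambridge University Press, 1997.

\bibitem{Woo2012} T. D. Wooley, \emph{Vinogradov's mean value theorem via efficient congruencing}, Ann. of Math. (2) \textbf{175} (2012), 1575--1627.

\bibitem{Woo2016} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. \textbf{294} (2016), 532--561; arXiv:1401.3150.

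\bibitem{Woo2019} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.

\end{thebibliography}
\end{document}
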